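\documentclass[11pt]{amsart}
\usepackage{amsfonts,amssymb}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\ttt}{\mathfrak{t}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\lab}{lab}

\begin{document}
\title[The restricted Cherednik algebra of $G(r,p,n)$]{Jack polynomials and the irreducible modules for the restricted Cherednik algebra of $G(r,p,n)$.}
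\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the graded characters of all irreducible lowest weight modules for the rational Cherednik algebra of $G(r,1,n)$ at $\kappa=0$, for all values of the other parameters. They are obtained by a Kazhdan--Lusztig recursion from an explicit statistic on the tableaux indexing generalized Jack polynomials. For $G(r,p,n)$ we deduce the Hilbert series and the Dunkl--Opdam weight multiplicities of every such module. We also describe all submodules of the coinvariant ring, and a Jack polynomial basis of each of its composition factors, for every parameter with $c_0\neq0$.
\end{abstract}

\maketitle

\section{Introduction.}

This paper computes the characters of the irreducible lowest weight modules $L(\lambda)$ for the rational Cherednik algebra $\HH$ of $G(r,p,n)$ at $\kappa=0$. These are the irreducible modules for the restricted Cherednik algebra. We allow an arbitrary lowest weight $\lambda$, and the parameters need not be generic.

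For $G(r,1,n)$ and generic parameters, the Hilbert series of $L(\lambda)$ is given by the hook formula
\begin{equation*}
\frac{\dim S^\lambda}{(1-q)^n}\prod_{b\in\lambda}\left(1-q^{r\,\mathrm{hook}(b)}\right).
\end{equation*}
For the trivial representation this is the Hilbert series of the coinvariant ring. Griffeth \cite{Gri1} proved that at generic parameters the coinvariant ring of $G(r,p,n)$ is $L(\one)$, gave it a basis of non-symmetric Jack polynomials, and decomposed it into the descent representations of \cite{ABR} and \cite{BaBi}.

The problem of finding the graded characters of all $L(\lambda)$ goes back to Gordon \cite{Gor}; see the survey \cite{Thi}. For $G(r,1,n)$ and generic parameters they are specializations of wreath Macdonald polynomials (\cite{Gor}, \cite{MaTh}). At special parameters one knows the blocks \cite{Mar}, that the ungraded decomposition matrix of a block has rank one \cite{BoRo}, and, for Weyl groups, which $L(\lambda)$ are irreducible for the group (\cite{Ciu}, \cite{BeTh}). We know of no earlier determination of the dimensions of all $L(\lambda)$ at special parameters, even in type $B_n$.

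Our main result is Theorem \ref{main theorem}. We attach to $\lambda$ an explicit series $X_\lambda$ in $q$ and an extra variable $v$. It is a sum over tableaux, multiplied by a deformation of the hook product. There is a unique combination
\begin{equation*}
C_\lambda=\sum_\mu p_{\lambda\mu}X_\mu\quad\text{with}\quad p_{\lambda\mu}\in\delta_{\lambda\mu}+qv\,\ZZ[v][[q]]
\end{equation*}
that is fixed by $v\mapsto v^{-1}$, and at $v=1$ it is the character of $L(\lambda)$. This gives the graded $G(r,1,n)$-characters and the graded decomposition numbers. Theorem \ref{coinvariant theorem} treats the coinvariant ring in closed form and removes the genericity hypothesis from \cite{Gri1}. One case remains incomplete. When $L(\lambda)$ splits on restriction to $G(r,p,n)$, we obtain the weights and Hilbert series of the summands, but not their separate characters as representations of the group.

The proof combines several known methods. The Jack polynomials we use are those of \cite{Gri2}. The algebra of Section \ref{tableaux section} is Webster's cylindrical version \cite{Web2} of the algebras of \cite{KhLa} and \cite{Rou}, and our passage to it follows \cite{BrKl} and \cite{Web1}. Realizing Verma modules in the homology of spaces of quasimaps is the idea of \cite{BFFR}, \cite{Nak} and \cite{HKW}; see \cite{BoTa} and \cite{VaVa} for recent developments. We extract irreducible modules from this homology by Ginzburg's method \cite{ChGi}, and our local calculation is a relative of those in \cite{Kuz} and \cite{BFGM}. The recursion is modeled on \cite{LLT}. We expect the $p_{\lambda\mu}$ to be related to the canonical bases of \cite{BeMi}, but we neither prove nor use this.

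\section{Preliminaries and notation}

Let $\zeta=e^{2\pi i/r}$, let $\zeta_i\in G(r,1,n)$ be the diagonal matrix with $\zeta$ in position $i$, and put $e_{ij}=\frac1r\sum_l\zeta^{-lj}\zeta_i^l$. Fix parameters $\kappa$, $c_0$ and $d_j$ for $j\in\ZZ/r\ZZ$. The algebra $\HH$ for $G(r,1,n)$ is generated by the group and two polynomial rings $\CC[x_1,\dots,x_n]$ and $\CC[y_1,\dots,y_n]$. The group acts on the $y_i$ by its defining representation and on the $x_i$ by the dual one, and
\begin{align*}
[y_i,x_j]&=c_0\sum_{l=0}^{r-1}\zeta^{-l}\zeta_i^ls_{ij}\zeta_i^{-l}\qquad(i\ne j),\\
[y_i,x_i]&=\kappa-\sum_j(d_j-d_{j-1})e_{ij}-c_0\sum_{j\neq i}\sum_{l=0}^{r-1}\zeta_i^ls_{ij}\zeta_i^{-l}.
\end{align*}
When $d_{j+r/p}=d_j$ for all $j$, the algebra for $G(r,p,n)$ is the subalgebra generated by that group and the $x_i$ and $y_i$. As in \cite{Gri1}, we do not consider the additional parameter available when $n=2$ and $p$ is even.

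The \emph{Dunkl--Opdam subalgebra} $\ttt$ is the commutative algebra generated by the diagonal matrices in the group and the elements $z_i=y_ix_i+c_0\sum_{j<i}\sum_l\zeta_i^ls_{ij}\zeta_i^{-l}$. The \emph{generalized graded affine Hecke algebra} $\mathcal H$ is generated by $\ttt$ and the group. The intertwining operators are
\begin{equation*}
\sigma_k=s_k+\frac{c_0}{z_k-z_{k+1}}\sum_{l=0}^{r-1}(\zeta_k\zeta_{k+1}^{-1})^l,\qquad\Phi=x_ns_{n-1}\cdots s_1,\qquad\Psi=y_1s_1\cdots s_{n-1}.
\end{equation*}

For an $r$-partition $\lambda=(\lambda^0,\dots,\lambda^{r-1})$ of $n$, let $S^\lambda$ be the irreducible representation of $G(r,1,n)$, and let $M(\lambda)=\CC[x]\otimes S^\lambda$ be the Verma module, graded by degree in $x$. Unless stated otherwise $\kappa=0$. Then $L(\lambda)$ is the unique graded irreducible quotient of $M(\lambda)$. The \emph{graded $\ttt$-character} of a module records the dimensions of its generalized weight spaces in each degree. For a box $b\in\lambda^j$ put $\beta(b)=j$, and let $\mathrm{ct}(b)$ be its column number minus its row number.

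The case $c_0=0$ is elementary, since $\HH=\HH_1^{\otimes n}\rtimes S_n$ with $\HH_1$ the algebra of rank one. In the $j$th Verma module for $\HH_1$ we have $y.x^P=(d_{j-P}-d_j)x^{P-1}$. Its irreducible quotient $L_j$ therefore has basis $1,\dots,x^{l-1}$, where $l>0$ is minimal with $d_{j-l}=d_j$. The $L_j$ are pairwise non-isomorphic, so by Clifford theory $L(\lambda)$ is induced from $\bigotimes_j(L_j^{\otimes|\lambda^j|}\otimes S^{\lambda^j})$.

From now on $c_0\neq0$, and we rescale the parameters so that $rc_0=1$. The \emph{label} of a box is $\lab(b)=d_{\beta(b)}+\mathrm{ct}(b)$. We write $\mu\sim\lambda$ if $\mu$ and $\lambda$ have the same multiset of labels.

\section{Tableaux with real entries}\label{tableaux section}

We consider elements that are black or red and carry a complex label. Write $b\to b'$ if $b'$ is black and $b$ is either black with label $\lab(b')-1$ or red with label $\lab(b')$. Put $\la b,b'\ra=1$ if $b\to b'$ or $b'\to b$, put $\la b,b'\ra=-2$ if both are black with the same label, and put $\la b,b'\ra=0$ otherwise.

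A \emph{shape} $\Pi$ is a poset which is a disjoint union of components of two kinds.
\begin{itemize}
\item[(a)] A \emph{Young component} of charge $d$ consists of the boxes of a partition, with their usual order, and a red minimum element labeled $d$. The box $b$ is black with label $d+\mathrm{ct}(b)$.
\item[(b)] A \emph{shifted component} with rows $\nu_1>\dots>\nu_k\geq0$ consists of the pairs $(m,i)$ with $-1\le i<\nu_m$. The element $(m,-1)$ is red with label $0$, and $(m,i)$ is black with label $i$ for $i\ge0$. The order is generated by $(m,i-1)<(m,i)<(m+1,i-1)$.
\end{itemize}
In each component, covering pairs have pairing $1$, incomparable pairs have pairing $0$, and at least two elements lie between any two black elements with the same label. The red elements are placed at distinct points of $[0,1)$, one of them at $0$, with those of a component consecutive and in increasing order. Let $h(b)$ be the position of the first red element in the component of $b$.

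A \emph{configuration} is a function $\xi:\Pi\to\RR$ with the prescribed values on red elements and with no two values congruent modulo $\ZZ$. We identify it with its chamber for the arrangement of hyperplanes $H:\xi(b)=\xi(b')+m$, where $m\in\ZZ$ and $b\ne b'$ are not both red. Put $\la H\ra=\la b,b'\ra$. Call $H$ \emph{internal} if $m=0$ and $b,b'$ are in one component. A \emph{tableau} is an order preserving configuration. The tableaux form a convex region, whose walls are the internal hyperplanes of covering pairs.

In the \emph{initial tableau} $\xi_0$, each component is listed row by row, with each black element just to the right of the red element of its Young component or shifted row. Define
\begin{equation}\label{degree}
\deg\xi=\sum_{H\text{ separating }\xi\text{ from }\xi_0}\la H\ra.
\end{equation}

The \emph{points} of $\xi$ are the numbers $\xi(b)+m$ for $m\in\ZZ$, with the color and label of $b$. The \emph{weight} of $\xi$ is $\wt\xi=(\eta,\alpha)$. Here $\eta$ is the word of colors and labels of the points in $[0,1)$, and $\alpha_i=\sum\lfloor\xi(b)\rfloor$, summed over black $b$ labeled $i$. We write $q^\gamma(\eta,\alpha)=(\eta,\alpha+\gamma)$, with $q^\gamma=\prod q_i^{\gamma_i}$. If there are $N$ red elements, the \emph{height} of a weight is $\hgt(\wt\xi)=\sum_{b\text{ black}}\lfloor N\xi(b)\rfloor$, computed after making the red points equally spaced. The initial tableau has minimal height and is the only tableau of its weight.

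Let $V(\Pi)$ be the free $\CC[\hbar^{\pm1}]$-module with basis $f_\xi$ indexed by tableaux. For a point $a=\xi(b)+m$ put $u_af_\xi=\hbar(h(b)+m)f_\xi$. For consecutive points $a<a'$, not both red, let $s\xi$ be the adjacent chamber in which they are interchanged, and define the \emph{crossing}
\begin{equation}\label{crossing}
\tau f_\xi=\begin{cases}(u_a-u_{a'})f_{s\xi}&\text{if }a\to a',\\
(f_{s\xi}-f_\xi)/(u_a-u_{a'})&\text{if }\la a,a'\ra=-2,\\
f_{s\xi}&\text{otherwise.}\end{cases}
\end{equation}
Here $u_a,u_{a'}$ stand for their eigenvalues on $f_\xi$, and $f_{s\xi}=0$ if $s\xi$ is not a tableau. Points are specified by their place in the periodic word, so these are operators between weight spaces.

We have $u_a=u_{a'}$ exactly if the hyperplane crossed is internal. The coefficient of $f_{s\xi}$ depends only on that hyperplane and on the direction of crossing. We use the following \emph{rescaling principle}. If $c_H^\pm$ and $\tilde c_H^\pm$ are two systems of non-zero coefficients of this kind with $c_H^+c_H^-=\tilde c_H^+\tilde c_H^-$, then they differ by a rescaling of the basis. Indeed, with $+$ the direction away from $\xi_0$, multiply $f_\xi$ by the product of $c_H^+/\tilde c_H^+$ over the hyperplanes separating $\xi$ from $\xi_0$.

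The $u$'s commute, and a crossing commutes with the $u$'s and crossings at other points. For consecutive points numbered $1,2,3$ we have
\begin{gather*}
u_2\tau_1-\tau_1u_1=\tau_1u_2-u_1\tau_1=\begin{cases}1&\la1,2\ra=-2,\\0&\text{otherwise,}\end{cases}\qquad
\tau_1^2=\begin{cases}u_1-u_2&1\to2,\\u_2-u_1&2\to1,\\0&\la1,2\ra=-2,\\1&\text{otherwise,}\end{cases}\\
\tau_1\tau_2\tau_1-\tau_2\tau_1\tau_2=\begin{cases}-1&\la1,3\ra=-2\text{ and }1\to2,\\1&\la1,3\ra=-2\text{ and }2\to1,\\0&\text{otherwise.}\end{cases}
\end{gather*}
These are the relations of \cite{KhLa}, \cite{Rou}, \cite{Web2}. If non-tableaux are retained, they are identities of rational functions following from \eqref{crossing}. No denominator vanishes, since among three consecutive points of a tableau no two black ones have the same label and the same eigenvalue. Discarding non-tableaux preserves the relations: a gallery that leaves the region and returns crosses a wall in both directions, and one of the two coefficients is zero.

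Let $A$ be the algebra defined by these relations at $\hbar=0$, with an idempotent for each weight. Thus $u_{a+1}=u_a$, and $u_a=0$ for red $a$. It depends on the order of the red elements but not on their positions. It is graded by $\deg u_a=2$ and $\deg\tau=\la a,a'\ra$.

Put $\deg\hbar=2$ and $\deg f_\xi=\sum(\la H\ra-\deg c_H^+)$, summed as in \eqref{degree}. This makes \eqref{crossing} homogeneous. Let $\tilde\Delta(\Pi)$ be the $\CC[\hbar]$-submodule of $V(\Pi)$ generated by $f_{\xi_0}$ under all the operators, and let $\Delta(\Pi)=\tilde\Delta(\Pi)/\hbar\tilde\Delta(\Pi)$. For a graded $A$-module $M$, put $\ch M=\sum_\omega(\ch M)_\omega e^\omega$, where $(\ch M)_\omega=\sum_kv^k\dim M_{\omega,k}$.

For $\nu\in\ZZ_{\geq0}^N$, the \emph{row shape} $\nu$ has $N$ Young components of charge $0$. The $j$th is a single row of length $\nu_j$, with red element at $(j-1)/N$. Its initial weight is denoted $\omega_\nu$.

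\begin{lemma}\label{basis lemma}
\begin{itemize}
\item[(a)] $\ch\Delta(\Pi)=\sum_\xi v^{\deg\xi}e^{\wt\xi}$, summed over tableaux.
\item[(b)] $\Delta(\Pi)$ has a unique graded irreducible quotient $\cL(\Pi)$, and $\ch\cL(\Pi)$ is fixed by $v\mapsto v^{-1}$.
\item[(c)] Suppose an $A$-module is generated by a vector of weight $\omega_\nu$ that is killed by the $u$'s and by the crossings of two elements of one row, red elements included. Then it is a quotient of $\Delta(\nu)$.
\end{itemize}
\end{lemma}
\begin{proof}
For each chamber $\xi$ choose a minimal gallery from $\xi_0$ that crosses its internal hyperplanes first. To do this, pass through the chamber in which each component stays near its red elements but is ordered as in $\xi$. Let $\tau_\xi$ be the corresponding product of crossings.

In a hyperplane arrangement, two minimal galleries with the same ends differ by moves across faces of codimension two, and a non-minimal gallery can be so moved until it backtracks. Each such face here meets four or six chambers. By the relations and induction on length, the vectors $\tau_\xi f_{\xi_0}$ span $\tilde\Delta(\Pi)$.

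If $\xi$ is not a tableau, its gallery crosses only hyperplanes of pairing $0$ before it leaves through a wall, so $\tau_\xi f_{\xi_0}=0$. If $\xi$ is a tableau, $\tau_\xi f_{\xi_0}$ is a non-zero multiple of $f_\xi$ plus terms indexed by chambers closer to $\xi_0$. This proves (a). For a row shape, the gallery to a non-tableau begins with a crossing inside a row. Hence the universal module in (c) is spanned by vectors $\tau_\xi f$ that map to a basis of $\Delta(\nu)$, proving (c).

Define a diagonal form on $V(\Pi)$ by $(f_\xi,f_\xi)=\prod c_H^-/c_H^+$, over the same hyperplanes as in \eqref{degree}. It has degree zero, the $u$'s are self-adjoint, and each crossing is adjoint to its reverse. The initial weight space of $\tilde\Delta(\Pi)$ is $\CC[\hbar]f_{\xi_0}$, so the form takes values in $\CC[\hbar]$ on $\tilde\Delta(\Pi)$. Its radical modulo $\hbar$ is the largest submodule with zero initial weight space. On the quotient it pairs degrees $k$ and $-k$ perfectly, which proves (b).
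\end{proof}

\section{Generalized Jack polynomials}

The shape of an $r$-partition $\lambda$ has Young components $\lambda^j$ of charge $d_j$, with red elements at $\theta_j=(r-1-j)/r$. We denote it again by $\lambda$. The \emph{size} of a tableau is
\begin{equation*}
|\xi|=\sum_{b\in\lambda}\lfloor r(\xi(b)-\theta_{\beta(b)})\rfloor=\hgt(\wt\xi)-\hgt(\wt\xi_0).
\end{equation*}

We recall Theorem 5.1, Lemma 5.3 and the relations among the intertwiners from \cite{Gri2}. Let $\kappa$ be a formal variable. For $\mu\in\ZZ_{\ge0}^n$, let $w_\mu$ be the longest permutation making $\mu$ non-decreasing. Over $\CC((\kappa))$, the module $M(\lambda)$ has a basis $f_{\mu,T}$ of degree $|\mu|$, where $T$ runs over standard Young tableaux, and the $f_{0,T}$ span $S^\lambda$. Let $b_k$ be the box of $T$ containing $w_\mu(k)$, and let $0\le j_k<r$ be congruent to $\beta(b_k)-\mu_k$. Then
\begin{equation}\label{eigenvalues}
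\zeta_kf_{\mu,T}=\zeta^{j_k}f_{\mu,T}\quad\text{and}\quad z_kf_{\mu,T}=\left(\kappa(\mu_k+1)+d_{j_k-1}-\lab(b_k)\right)f_{\mu,T}.
\end{equation}
These weights are distinct, so the basis exists for every complex value of the $d_j$.

We encode $(\mu,T)$ by the tableau
\begin{equation*}
\xi(b_k)=\theta_{\beta(b_k)}+\frac1r\left(\mu_k+1-\frac k{n+1}\right).
\end{equation*}
Then $\sigma_k$ interchanges the fractional parts of $r\xi(b_k)$ and $r\xi(b_{k+1})$. The operator $\Phi$ moves $b_1$ rightward past a red point, and $\Psi$ moves $b_n$ leftward past one. Each intertwiner sends a basis vector to a non-zero multiple of the one so obtained, or to zero if the result is not a tableau. If $j_k\ne j_{k+1}$, then $\sigma_k=s_k$ and the multiple is $1$. The other multiples depend only on the hyperplane crossed and the direction. They satisfy $\Psi\Phi=z_1$, and $\sigma_k^2=1-(z_k-z_{k+1})^{-2}$ when $j_k=j_{k+1}$.

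Call a $\ttt$-weight \emph{sorted} if $j_1\le\dots\le j_n$. Shuffles identify every weight space with a sorted one. The basis vectors of sorted weight correspond bijectively to the tableaux of Section \ref{tableaux section}, and $|\mu|=|\xi|$. At $\kappa=0$, the sorted weight carries the same information as the word $\eta$. So we may write graded $\ttt$-characters as series in the symbols $q^de^\eta$. To get a Hilbert series, replace $e^\eta$ by $n!/\prod_jn_j!$, where $n_j$ is the number of $k$ with $j_k=j$.

\begin{proposition}\label{comparison}
The sorted generalized weight space of $M(\lambda)$ with word $\eta$ and degree $d$ is the sum of the $\Delta(\lambda)_\omega$ with word $\eta$ and $\hgt\omega=\hgt(\wt\xi_0)+d$. Graded submodules of $M(\lambda)$ correspond to the subspaces of $\Delta(\lambda)$ that are graded by $(\eta,d)$ and stable under the $u$'s and $\tau$'s. Under this correspondence $L(\lambda)$ becomes $\cL(\lambda)$.
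\end{proposition}
\begin{proof}
Work over $\CC[[\kappa]]$ with $\hbar=r\kappa$. Each graded piece of $M(\lambda)$ is free of finite rank and splits according to the weights modulo $\kappa$. Let $a$ be the point of $b_k$ in $[0,1)$, and let $a^+$ be the next red point. Then \eqref{eigenvalues} reads
\begin{equation*}
z_k=(\lab(a^+)+u_{a^+})-(\lab(a)+u_a).
\end{equation*}
Hence $\ttt$ and the weight projections act through the same algebra as the power series in the $u$'s and the weight projections.

For consecutive points $a<a'$ put $\delta=\lab(a)+u_a-\lab(a')-u_{a'}$. The product of the coefficients of the two intertwiners crossing them is $1-\delta^{-2}$ if both are black, and $-\delta$ if $a'$ is red. Suppose $\la a,a'\ra=-2$. Then $\delta=u_a-u_{a'}$ changes sign on crossing, so we may rescale to make $\sigma_kf_\xi=(1+\delta^{-1})f_{s\xi}$. This gives
\begin{equation*}
s_k-1=\tau\,(1+u_a-u_{a'}).
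\end{equation*}
In every other case, the product is $\tau^2$ times an invertible power series in $u_a-u_{a'}$ that depends only on the labels and colors. We rescale so that this series appears in one of the two directions, chosen according to the labels and colors. The intertwiner is then $\tau$ times a unit, and $\sigma_k-s_k=\delta^{-1}$ is a power series.

Now $\HH$ is generated by $\ttt$, the $s_k$, $\Phi$ and $\Psi$. It therefore generates the same operators between sorted weight spaces as the $u$'s and $\tau$'s. Both lattices are generated by $f_{\xi_0}$, so they agree. Reduce modulo $\kappa$. The last assertion follows because the radical of the form is the largest subspace of the stated kind not containing $f_{\xi_0}$.
\end{proof}

\begin{lemma}\label{factors}
Every graded irreducible subquotient of $\Delta(\nu)$, for a row shape $\nu$, is $v^kq^\gamma\cL(\nu')$ for a permutation $\nu'$ of $\nu$, an integer $k$, and some $\gamma\geq0$.
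\end{lemma}
\begin{proof}
Apply Proposition \ref{comparison} with $r=N$ and all $d_j=0$. The lowest degree part of the corresponding $\HH$-subquotient is killed by the $y_i$ and contains some $S^{\mu}$. The labels of $\mu$ are those of $\nu$, so $\mu$ is a row shape $\nu'$ that permutes $\nu$. The initial vector of $S^\mu$ is killed by the $u$'s and by the crossings inside rows, and so are its homogeneous components. Now apply Lemma \ref{basis lemma}(c). Finally, $\gamma\ge0$ because $q^\gamma\omega_{\nu'}$ is the weight of a tableau.
\end{proof}

\section{Row shapes and Laumon spaces}

In this section $\lambda\in\ZZ_{\ge0}^N$ is a row shape, $\nu$ and $\mu$ denote permutations of $\lambda$, and $\theta_j=(j-1)/N$. Put $J_i=\{j\mid\lambda_j>i\}$ and $n_i=|J_i|$ for $i\geq-1$. Let $\rho_i=n_{i-1}-n_i$ be the number of rows of length $i$, and define
\begin{equation}\label{D def}
D=\prod_{0\le i<j}\ \prod_{k=1}^{\rho_j-\rho_i}\left(1-q_i\cdots q_{j-1}v^{2k+\rho_i-\rho_j}\right).
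\end{equation}
We will prove that $D\ch\Delta(\lambda)$ involves only positive powers of $v$, apart from its leading term, when it is expanded in irreducible characters.

We work over a finite field $\FF$, with $\ell$-adic coefficients identified with $\CC$. When counting points over an extension with $Q$ elements, we put $v=Q^{-1/2}$.

A \emph{filtered bundle} is a free $\FF[t]$-module $\cV$ together with an increasing, right continuous family of lattices $V(x)\subset\cV\otimes\FF(t)$ over the local ring at $t=\infty$. The family is indexed by $x\in\RR$ and satisfies $V(x+1)=tV(x)$. Each pair $(\cV,V(x))$ is a vector bundle on $\PP^1$. Give $t^me_j$ the \emph{level} $\theta_j+m$. Let $\cV_{-1}=\FF[t]^N$, with $V_{-1}(x)$ generated by the monomials of level at most $x$.

Given a weight $\omega=(\eta,\alpha)$, choose points realizing $\eta$. Let $Y_\omega$ be the scheme of chains of filtered bundles $\cV_{-1}\supset\cV_0\supset\cV_1\supset\cdots$ with $V_i(x)\subset V_{i-1}(x)$ such that, for $i\geq0$:
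\begin{itemize}
\item[(i)] $\cV_i$ has rank $n_i$, and $(\cV_i,V_i(1^-))$ has degree $-\alpha_i$;
\item[(ii)] $V_i(x)$ jumps exactly at the black points labeled $i$, each time by one dimension.
\end{itemize}
This parabolic Laumon space is closed in a product of Quot schemes of $\mathcal O^N$, so it is projective.

\begin{lemma}
$Y_\omega$ is smooth, of pure dimension $\delta(\omega)=-\chi(C)$, where $C$ is the complex of sheaves of filtered maps
\begin{equation*}
\bigoplus_{i\ge0}\mathcal Hom(\cV_i,\cV_i)\longrightarrow\bigoplus_{i\geq0}\mathcal Hom(\cV_i,\cV_{i-1})
\end{equation*}
in degrees $0$ and $1$.
\end{lemma}
\begin{proof}
The complex $C$ controls the deformations of the chain, and $H^0(C)=0$ because the maps are injective. By Serre duality, $H^2(C)$ is dual to the space of tuples of $\FF[t]$-linear maps $B_i:\cV_{i-1}\to\cV_i$ that lower the filtration by more than $1$ and satisfy $B_{i+1}=B_i|_{\cV_i}$. But $B_0e_j\in\FF[t]^N$ has negative level, so it is zero. Hence $H^2(C)=0$.
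\end{proof}

By Riemann--Roch,
\begin{equation}\label{delta shift}
\delta(q^\gamma\omega)=\delta(\omega)+\sum_i\gamma_i(n_{i-1}-n_{i+1}).
\end{equation}

Let $Z\subset\prod_{i\geq0}\PP(\bigwedge^{n_i}\FF[t]^N)$ be the locus of Pl\"ucker vectors of flags over $\FF(t)$. Only finite dimensional pieces of $Z$ will occur. The determinants of the $\cV_i$ define proper maps $\pi_\omega:Y_\omega\to Z$. Let $\cF_\omega$ be the direct image of the constant sheaf, twisted by $\delta(\omega)/2$. Its trace function is $z\mapsto v^{\delta(\omega)}\#\pi_\omega^{-1}(z)$, and its class in the Grothendieck group of mixed complexes is self-dual.

Let $z_\lambda=(e_{J_i})_i$, where $e_J=\bigwedge_{j\in J}e_j$, and put $F_\omega=\pi_\omega^{-1}(z_\lambda)$. Let $O$ be the orbit of $z_\lambda$ under the constant upper triangular matrices. Let $X\subset Z$ be the open set where, for each $i$, the monomial $e_{J_i}$ occurs in the $i$th vector. Then
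\begin{equation}\label{O description}
O=\{z\in X\mid\text{for each $i$, no monomial in the $i$th vector has higher level than }e_{J_i}\}.
\end{equation}
To see this, take $z$ in the right side. The Pl\"ucker coordinate of $J_i$ is a non-zero constant. The coordinate obtained by replacing $j\in J_i$ by $j'\notin J_i$ is constant, and it vanishes unless $j'<j$. So each subspace is constant and lies in the Schubert cell of $J_i$. The other inclusion is clear.

In particular $O$ is closed in $X$. A unipotent subgroup acts simply transitively on $O$, so $\pi_\omega^{-1}(O)\cong O\times F_\omega$.

\begin{proposition}\label{fiber prop}
We have $\dim O=\delta(\omega_\lambda)$ and
\begin{equation}\label{fiber count}
v^{\delta(\omega)}\#F_\omega=v^{\dim O}(\ch\Delta(\lambda))_\omega.
\end{equation}
The perverse constituents of $\cF_\omega|_X$ supported in $O$ have total trace $v^{\dim O}(\ch\cL(\lambda))_\omega$ at every point of $O$.
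\end{proposition}
\begin{proof}
Let $\mathbb G_m$ act on each monomial with weight $N$ times its level. These weights are distinct, so the fixed points in $Y_\omega$ are the finitely many monomial chains. Those in $F_\omega$ correspond to the tableaux $\xi$ of shape $\lambda$ and weight $\omega$: the bundle $\cV_i$ has basis $e_j$ for $j\in J_i$, and $e_j$ enters its filtration at the value of $\xi$ on the box labeled $i$ in row $j$. Measured in levels, the tangent character at $\xi$ is
\begin{equation}\label{tangent}
\Big(\sum_{b'\to b}-\sum_{\substack{b,b'\text{ black}\\\lab b=\lab b'}}\Big)\sum_{m\in\ZZ}\big([\xi(b')+m\le\xi(b)]-[m<0]\big)\,e^{h(b')+m-h(b)},
\end{equation}
where $[\cdot]$ is $1$ or $0$ according as the statement is true or false.

For a non-zero exponent, the first bracket equals $1$ at $\xi_0$ exactly if the exponent is negative. So all tangent weights at $\xi_0$ are negative. Moreover, crossing $H$ away from $\xi_0$ adds $\la H\ra$ to the number of positive weights minus the number of negative ones. Thus $\xi$ has $(\delta(\omega)+\delta(\omega_\lambda)-\deg\xi)/2$ negative weights.

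By \eqref{O description}, $O$ is the set of points that flow to $z_\lambda$ in the negative directions. Hence $O\times F_\omega$ is paved by the negative Bia\l ynicki-Birula cells of these fixed points. The projective variety $F_{\omega_\lambda}$ has only one fixed point, so it is a point and $\dim O=\delta(\omega_\lambda)$. Equation \eqref{fiber count} follows. Also the cohomology of $F_\omega$ is even, and Frobenius acts on $H^{2k}$ by $Q^k$.

Place $H_{2k}(F_\omega)$ in degree $\delta(\omega)-\dim O-2k$. Then $\bigoplus_\omega H_*^{\mathbb G_m}(F_\omega)$ is a free $\CC[\hbar]$-module with the same graded rank as $\tilde\Delta(\lambda)$ in each weight. For a point $a$ let $E_a$ be the line bundle given by the jump at $a$, and let $u_a$ be its Chern class. Consider consecutive points $a<a'$.
\begin{itemize}
\item If $a\to a'$, the zero scheme of the natural map $E_{a'}\to E_a$ is the Laumon space in which the points are interchanged. It is smooth of codimension one. The two crossings are the Gysin map and the direct image.
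\item If $\la a,a'\ra=-2$, forgetting the lattice between the two jumps is a $\PP^1$-bundle. The crossing is direct image followed by pullback.
\item Otherwise, interchanging the points does not change the space.
\end{itemize}
All these maps lie over $Z$, and they have the required degrees. By the localization formula they act on the classes of fixed points by \eqref{crossing}. So $\tilde\Delta(\lambda)$ is contained in the equivariant homology, and the equality of graded ranks shows that they are equal. Therefore $\bigoplus_\omega H_*(F_\omega)\cong\Delta(\lambda)$.

Let $\iota$ be the inclusion of $O$ in $X$. The map $\iota^!\cF_\omega\to\iota^*\cF_\omega$ induces a map $H_*(F_\omega)\to H^*(F_\omega)$ on stalks. By the decomposition theorem \cite{BBD}, its image is the stalk of the summands supported in $O$. Indeed, for any other simple summand $\iota^!$ and $\iota^*$ lie in disjoint ranges of degrees.

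The operators above come from morphisms among the $\cF_\omega$, so they commute with this map. On cohomology each acts as the transpose of its reverse. The map is therefore a contravariant form on $\Delta(\lambda)$. It is non-zero in weight $\omega_\lambda$, where $\pi_{\omega_\lambda}^{-1}(O)$ is open. So its image is $\cL(\lambda)$. A class of degree $k$ maps to a class of trace $v^{\dim O-k}$, and Lemma \ref{basis lemma}(b) finishes the proof.
\end{proof}

We next count the other fibers. Write a point of $Z$ as $z=(g_ip_i)_i$, with $p_i$ primitive of degree $\epsilon_i$ and $g_i$ a monic polynomial. By the Iwasawa and Bruhat decompositions, an automorphism of the filtration $V_{-1}(x)$ over $\FF(t)$ carries the flag of $z$ to the coordinate flag of a unique $\nu$. Such an automorphism preserves levels, so the highest level occurring in $g_ip_i$ is $\sum_{\nu_j>i}\theta_j+\epsilon_i+\deg g_i$. Summing over $i$ and using \eqref{O description},
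\begin{equation}\label{height inequality}
\hgt(q^{\epsilon+\deg g}\omega_\nu)>\hgt(\omega_\lambda)\quad\text{for }z\in X\setminus O.
\end{equation}

For a monic irreducible polynomial $\pp$, put $\gamma(\pp)=(\mathrm{ord}_\pp\,g_i)_i$. For a series $E=\sum E_\gamma(v)q^\gamma$, define
\begin{equation}\label{phi def}
\varphi^E(z)=v^{\delta(q^\epsilon\omega_\nu)}\,q^{\epsilon+\deg g}\,E\ch\Delta(\nu)\prod_\pp(EK)_{\gamma(\pp)}(v^{\deg\pp}),
\end{equation}
where
\begin{equation*}
K=\prod_{0\le i<j}\prod_{k=1}^{\rho_j}\left(1-q_i\cdots q_{j-1}v^{2k+\rho_i-\rho_j}\right)^{-1}.
\end{equation*}

\begin{lemma}\label{trace lemma}
The trace of $\cF_\omega$ at $z$ is the coefficient of $e^\omega$ in $\varphi^1(z)$. There are self-dual classes $\cG_\omega$ whose traces are the coefficients of $\varphi^D$, such that no constituent of $\cG_\omega-\cF_\omega$ is supported in the closure of $O$.
\end{lemma}
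\begin{proof}
A point of $\pi_\omega^{-1}(z)$ consists of independent data at $\infty$ and at each $\pp$. The filtrations at $\infty$ are counted by \eqref{fiber count} for $\nu$, with the weight shifted by $\epsilon+\deg g$.

At $\pp$ we must count nested lattices of colengths $\gamma_i(\pp)$ in the saturated flag. Refine the flag to a complete one, and choose each $\cV_i$ inside the part of $\cV_{i-1}$ lying in the $i$th subspace. By Hermite normal form, there are $Q^{\deg\pp\sum_lm_l(n_i-l)}$ choices with diagonal exponents $m_1,\dots,m_{n_i}$. Write $l=n_j+k$ with $j>i$ and $1\le k\le\rho_j$. Then $m_l$ contributes to the colengths of $\cV_i,\dots,\cV_{j-1}$. After the normalization \eqref{delta shift}, each unit of $m_l$ contributes $v^{\deg\pp}$ to the power
\begin{equation*}
\sum_{i'=i}^{j-1}(n_{i'-1}-n_{i'+1})-2(n_i-l)=2k+\rho_i-\rho_j.
\end{equation*}
So the local factor is $K_{\gamma(\pp)}(v^{\deg\pp})$, proving the first assertion.

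Fix $i<j$ and $m\in\ZZ$, and put $q^\beta=q_i\cdots q_{j-1}$. Let $\PP^l$ be the projective space of polynomials of degree at most $l$. Multiplying the Pl\"ucker vectors numbered $i,\dots,j-1$ by such a polynomial is a finite map $\mathrm{mult}_l:Z\times\PP^l\to Z$. On families of classes indexed by weights with $\alpha\geq0$, define
\begin{equation*}
(\Theta_{\beta,m}\cG)_\omega=\sum_{l\ge0}v^{lm}\,\mathrm{mult}_{l*}(\cG_{q^{-l\beta}\omega}\boxtimes\CC_{\PP^l}),
\end{equation*}
where $v$ acts as the half Tate twist. These operators are unitriangular and commute, and duality interchanges $\Theta_{\beta,m}$ and $\Theta_{\beta,2-m}$.

On trace functions, $\Theta_{\beta,m}$ sums over the monic common divisors of $g_i,\dots,g_{j-1}$ and over all $l$ at least their degree. It therefore sends $\varphi^E$ to $\varphi^{E/(1-q^\beta v^m)}$. Obtain $\cG$ from $\cF$ by applying one operator $\Theta_{\beta,m}^{-1}$ for each factor of \eqref{D def}. For fixed $i,j$ the exponents in \eqref{D def} are stable under $m\mapsto2-m$, so $\cG$ is self-dual.

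Finally, $\cG_\omega-\cF_\omega$ is a combination of classes $\mathrm{mult}_{l*}(P\boxtimes\CC_{\PP^l})$ with $P$ simple perverse and $l\ge1$. Since $\mathrm{mult}_l$ is finite, each of their constituents has support $\mathrm{mult}_l(\mathrm{supp}\,P\times\PP^l)$. This set contains points with non-constant Pl\"ucker vectors, and the closure of $O$ does not.
\end{proof}

\begin{lemma}\label{purity lemma}
Let $\cG$ be a self-dual class on $X$. Suppose every irreducible closed $S\not\subset O$ has a dense open subset on which the trace of $\cG$ is bounded by a constant times $Q^{-\dim S/2}$. Then every simple perverse constituent of $\cG$ not supported in $O$ is pure of weight zero.
\end{lemma}
\begin{proof}
Simple mixed perverse sheaves are pure, and those of weight zero satisfy the stated bounds \cite{BBD}. Subtract them from $\cG$. If a constituent not supported in $O$ remains, choose one with maximal support $S$.

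On a dense open subset of $S$, the class is a combination of distinct irreducible pure lisse sheaves. By self-duality their largest weight exceeds $-\dim S$. Apply the bound to all powers of Frobenius at a closed point. It shows that the eigenvalues of this largest weight cancel. By the Chebotarev density theorem the lisse sheaves of this weight are then linearly dependent, which is a contradiction.
\end{proof}

\begin{proposition}\label{row prop}
Write $D\ch\Delta(\lambda)=\sum_{\mu,\gamma}m^\lambda_{\mu,\gamma}\,q^\gamma\ch\cL(\mu)$. Then $m^\lambda_{\lambda,0}=1$, and every other coefficient lies in $v\ZZ[v]$. The other coefficients vanish unless $\hgt(q^\gamma\omega_\mu)>\hgt(\omega_\lambda)$.
\end{proposition}
\begin{proof}
The expansion exists by Lemma \ref{factors}. The assertions about $m^\lambda_{\lambda,0}$ and heights are clear. We prove the rest for all permutations of $\lambda$ at once, by induction on $\hgt(q^\gamma\omega_\mu)-\hgt(\omega_\lambda)>0$.

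The coefficients of the characters $q^{\gamma'}\ch\cL(\nu)$ at the weights $q^{\gamma''}\omega_{\nu'}$ form a unitriangular matrix whose entries are fixed by $v\mapsto v^{-1}$. So the coefficient of $q^\gamma\ch\cL(\mu)$ in a combination $\chi$ of these characters is a finite sum $\sum c_\omega\chi_\omega$, with each $c_\omega$ fixed by $v\mapsto v^{-1}$. The class $\cG=\sum c_\omega\cG_\omega$ is self-dual. By \eqref{phi def}, its trace at $z$ is
\begin{equation}\label{trace of G}
v^{\delta(q^\epsilon\omega_\nu)}\,m^\nu_{\mu,\gamma-\epsilon-\deg g}\prod_\pp(DK)_{\gamma(\pp)}(v^{\deg\pp}).
\end{equation}

For $z\in X\setminus O$, the middle factor is in $\ZZ[v]$ by \eqref{height inequality} and induction. The factors of $K$ that are not cancelled by $D$ involve only positive powers of $v$. Hence \eqref{trace of G} is divisible by $v^{\delta(q^\epsilon\omega_\nu)+k}$, where $k$ is the number of distinct roots of $\prod g_i$.

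The points with given $\nu$ and $\epsilon$ and with all $g_i=1$ lie in the image of $Y_{q^\epsilon\omega_\nu}$. So the points with given $\nu$, $\epsilon$, $\deg g$ and $k$ form a constructible set of dimension at most $\delta(q^\epsilon\omega_\nu)+k$. Thus Lemma \ref{purity lemma} applies to $\cG|_X$.

By Proposition \ref{fiber prop} and Lemma \ref{trace lemma}, the constituents of $\cG|_X$ supported in $O$ have total trace $v^{\dim O}\sum c_\omega(\ch\cL(\lambda))_\omega=0$. The others are simple perverse sheaves of weight zero. On a dense open subset of $O$, their cohomology lies in degrees less than $-\dim O$. The trace of $\cG$ there is therefore bounded by a constant times $v^{\dim O+1}$. By \eqref{trace of G} this trace is $v^{\dim O}m^\lambda_{\mu,\gamma}$. Let $Q$ tend to infinity.
\end{proof}

\section{The irreducible modules for $G(r,p,n)$.}

We return to an $r$-partition $\lambda$ and arbitrary complex $d_j$. For $i\in\CC$ put
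\begin{equation*}
\rho_i=\left|\{(j,m)\mid 0\le j<r,\ m\geq1,\ d_j+\lambda^j_m-m+1=i\}\right|,
\end{equation*}
and define
\begin{equation}\label{X def}
D_\lambda=\prod_{i\in\CC}\prod_{l\geq1}\prod_{k=1}^{\rho_{i+l}-\rho_i}\left(1-q^{rl}v^{2k+\rho_i-\rho_{i+l}}\right),\qquad X_\lambda=D_\lambda\sum_\xi v^{\deg\xi}q^{|\xi|}e^{\eta(\xi)}.
\end{equation}
The sum is over tableaux of shape $\lambda$. The product is finite and depends only on the labels of $\lambda$. For generic parameters it is $\prod_b(1-q^{r\,\mathrm{hook}(b)}v)$.

These series, and the characters of Section \ref{tableaux section}, are unchanged apart from relabeling if we translate each class of the $d_j$ modulo $\ZZ$, keeping different classes far apart. For the tableaux and their pairings this is clear. For $D_\lambda$, note that the $j$th component contributes $1$ to $\rho_i$ for $i\in d_j-n-\ZZ_{\geq0}$, and $0$ for $i\in d_j+n+\ZZ_{>0}$. So an inequality $\rho_{i+l}>\rho_i$ can only come from the components of a single class. For the proofs we may therefore assume that all $d_j$ are integers with $d_j\geq n$.

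Put $k_j=d_j+1$. Let $\Sigma\lambda$ be the shape with $r$ shifted components, the $j$th having rows $(\lambda^j_m+k_j-m)_{1\le m\le k_j}$ and red elements in a short interval beginning at $\theta_j$. Let $\lambda^\sharp$ be the row shape with the same rows in the same order. Its rows are grouped into $r$ \emph{blocks}. The series \eqref{D def} for $\lambda^\sharp$ specializes to $D_\lambda$ at $q_i=q^r$. By Lemma \ref{basis lemma}(c), $\Delta(\Sigma\lambda)$ is a quotient of $\Delta(\lambda^\sharp)$. In particular $\cL(\Sigma\lambda)=\cL(\lambda^\sharp)$.

In a shifted component with $k$ rows, call $(m,i)$ \emph{frozen} if $m+i<k$. In every tableau the frozen elements lie in the closed interval between the first and last red elements of their component. The other elements are the boxes of $\lambda^j$, with their labels. Call a weight \emph{separated} if each such interval contains only the frozen elements, listed row by row. Contracting the $j$th interval to a red point labeled $d_j$ identifies the separated weights with the weights for $\lambda$. It also identifies the tableaux of separated weight with the tableaux of shape $\lambda$.

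\begin{lemma}\label{reduction}
\begin{itemize}
\item[(a)] The separated parts of $\ch\Delta(\Sigma\lambda)$ and $\ch\cL(\lambda^\sharp)$ are $\ch\Delta(\lambda)$ and $\ch\cL(\lambda)$.
\item[(b)] Every composition factor of $\Delta(\Sigma\lambda)$ is a shift of $\cL(\mu^\sharp)$ for some $\mu\sim\lambda$.
\item[(c)] $\ch\Delta(\Sigma\lambda)=\sum_w(-v)^{l(w)}\ch\Delta(w\lambda^\sharp)$, summed over $w\in\prod_jS_{k_j}$.
\end{itemize}
\end{lemma}
\begin{proof}
(a) The initial tableaux of $\Sigma\lambda$ and $\lambda$ are separated only by internal hyperplanes of pairing $0$. So either may be used as generator and as origin for degrees.

A component with $k$ rows has $k$ red elements and $\max(k-1-i,0)$ frozen black elements labeled $i$. The total pairing of a black point labeled $i\ge0$ with all of these is $1$ if $i=k-1$, and $0$ otherwise. This is its pairing with the contracted red point. Hence the two degree statistics agree, proving the assertion for $\Delta$.

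Consider the product of crossings that carries a black point $a$ across a frozen interval. Frozen elements cannot leave the interval, so this product sends $f_\xi$ to a multiple of $f_{s\xi}$. All points $a'$ in the interval have the same $u_{a'}$. The multiple is therefore $\pm(u_a-u_{a'})^e$, and the exponents for the two directions add up to the total pairing. After rescaling, these products are the crossings of $V(\lambda)$, up to signs depending only on the weight.

Thus $\tilde\Delta(\lambda)$ lies in the separated part of $\tilde\Delta(\Sigma\lambda)$. The graded ranks agree, so they are equal. For either form, a separated vector lies in the radical modulo $\hbar$ exactly if no product of these operators and the $u$'s sends it to a non-zero multiple of the generator. So the radicals agree.

(b) By Lemma \ref{factors}, a composition factor is a shift of some $\cL(\nu)$. Suppose $k=\nu_m\le\nu_{m+1}$ for two rows of one block, with boxes $b_0,b_1,\dots$ and $b_0',b_1',\dots$. Starting from $\xi_0$, move row $m$ past the next red element so that the order becomes $b_0,b_0',b_1,b_1',\dots$. The resulting tableau $\xi$ has degree $k$. No two boxes with the same label have crossed, so $f=\tau_\xi f_{\xi_0}$ is a non-zero multiple of $f_\xi$.

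Let $\tau'$ be the product of the $k$ crossings of $b_i$ with $b_i'$. By \eqref{crossing}, $(f,\tau'f)\neq0$. This pairing has degree $2k-2k=0$, so it is a non-zero constant. Hence $\cL(\nu)$ has a weight in which the red elements $m$ and $m+1$ are adjacent. But in every tableau of $\Sigma\lambda$ the element $(m,0)$ lies between them. So $\nu$ decreases strictly in each block, which means that $\nu=\mu^\sharp$ with $\mu\sim\lambda$.

(c) We adapt the involution of \cite{GeVi} so that it respects degrees. For a tableau of shape $w\lambda^\sharp$, let $p_m(i)$ for $i\geq-1$ be the entries in row $m$ of a block, with $p_m(i)=\infty$ past the end of the row. A \emph{violation} is a pair $(m,i)$ with $i\ge0$ and $p_{m+1}(i-1)<p_m(i)$. If there is no violation, then $w=1$ and we have a tableau of $\Sigma\lambda$, with the same degree.

Otherwise, in the first block that has a violation, choose one with $i$ minimal and then $m$ minimal. Call an index $i'$ \emph{free} if
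\begin{equation*}
\max(p_m(i'-1),p_{m+1}(i'-1))<\min(p_m(i'),p_{m+1}(i')).
\end{equation*}
By minimality, $i$ is free. Let $i^*$ be the largest free index, and interchange the tails of the two rows from index $i^*$ on. This preserves the weight, the free indices and the chosen violation. So it is an involution. It interchanges the two row lengths, and $l(w)$ is larger by $1$ when the long tail is in row $m+1$.

The only terms of \eqref{degree} that can change come from hyperplanes $\xi(b)=\xi(b')$ with $b$ in row $m$, $b'$ in row $m+1$, and at least one of them in a tail. Such a hyperplane counts exactly if $\xi(b)>\xi(b')$. No index after $i^*$ is free, so the tails interlace, beginning with the long one.

If the long tail is in row $m$, the only contribution is $1$, from its first element and $p_{m+1}(i^*-1)$. Suppose instead that the short tail, of length $k$, is in row $m$. The contribution is $0$ if $k=0$. Otherwise it is $1-2k+k+(k-1)=0$, where the terms come from $p_{m+1}(i^*-1)$ and from the elements of the long tail with equal, next and previous labels. So $l(w)+\deg\xi$ is preserved, and the two terms cancel.
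\end{proof}

\begin{theorem}\label{main theorem}
Suppose $\kappa=0$ and $rc_0=1$, and let the $d_j$ be arbitrary complex numbers. For each $r$-partition $\lambda$ of $n$ there are unique series $p_{\lambda\mu}\in\delta_{\lambda\mu}+qv\,\ZZ[v][[q]]$, for $\mu\sim\lambda$, such that
\begin{equation*}
C_\lambda=\sum_{\mu\sim\lambda}p_{\lambda\mu}X_\mu
\end{equation*}
is fixed by $v\mapsto v^{-1}$. Furthermore:
\begin{itemize}
\item[(a)] The graded $\ttt$-character of $L(\lambda)$ is $C_\lambda|_{v=1}$.
\item[(b)] In the completed Grothendieck group of graded $\HH$-modules, and hence for graded $G(r,1,n)$-characters,
\begin{equation*}
[L(\lambda)]=D_\lambda(q,1)\sum_{\mu\sim\lambda}p_{\lambda\mu}(q,1)\,[M(\mu)].
\end{equation*}
\item[(c)] Suppose $d_{j+r/p}=d_j$ for all $j$. Let $e$ be the order of the stabilizer of $\lambda$ in the group $\ZZ/p\ZZ$ that rotates its components by multiples of $r/p$. Over the algebra for $G(r,p,n)$, the module $L(\lambda)$ is a direct sum of $e$ irreducible modules, each with graded $\ttt$-character the restriction of $e^{-1}C_\lambda|_{v=1}$. Every irreducible lowest weight module for $G(r,p,n)$ arises in this way.
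\end{itemize}
\end{theorem}
\begin{proof}
The constant term of $X_\mu$ as a series in $q$ is the sum of the words of the standard Young tableaux on $\mu$. These words are distinct, and different $\mu$ have none in common. So if two solutions differ, their difference in the lowest degree in $q$ gives a non-zero element of $v\ZZ[v]$ fixed by $v\mapsto v^{-1}$. This is impossible, which proves uniqueness.

Inverting the unitriangular system of Proposition \ref{row prop} gives
\begin{equation*}
\ch\cL(\lambda^\sharp)=\sum_{\nu,\gamma}p_{\nu,\gamma}\,q^\gamma D\ch\Delta(\nu),
\end{equation*}
where $p_{\lambda^\sharp,0}=1$ and all other coefficients lie in $v\ZZ[v]$. By Lemma \ref{reduction}(b) and triangularity, $\ch\cL(\lambda^\sharp)$ is also a combination of the series $q^\gamma D\ch\Delta(\Sigma\mu)$ with $\mu\sim\lambda$. In Lemma \ref{reduction}(c), only the term $w=1$ is decreasing in every block. So the coefficients of this second expansion are the $p_{\mu^\sharp,\gamma}$. Taking separated parts and using Lemma \ref{reduction}(a),
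\begin{equation*}
\ch\cL(\lambda)=\sum_{\mu\sim\lambda}\sum_\gamma p_{\mu^\sharp,\gamma}\,q^\gamma D\ch\Delta(\mu).
\end{equation*}

Terms of minimal height on the right cannot cancel. Hence every term other than the leading one begins in height greater than that of the initial tableau of $\lambda$. Now replace $e^{(\eta,\alpha)}$ by $q^de^\eta$, where $d$ is the difference between its height and that initial height. We obtain a series of the required form. It is fixed by $v\mapsto v^{-1}$ by Lemma \ref{basis lemma}(b), and (a) follows from Proposition \ref{comparison}.

The class of $L(\lambda)$ is a $\ZZ[[q]]$-combination of the classes $[M(\mu)]$, whose $\ttt$-characters are linearly independent. So (a) implies (b).

For (c), the algebra for $G(r,p,n)$ is the fixed subalgebra of a cyclic group of automorphisms that permutes the $L(\lambda)$ by rotating components. By Clifford theory (see \cite{Gri2}), $L(\lambda)$ restricts to a sum of $e$ irreducibles, and all irreducible lowest weight modules arise in this way. The summands are permuted transitively by $\zeta_1$. Since $\zeta_1$ commutes with $\ttt$, they have the same graded $\ttt$-character.
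\end{proof}

The uniqueness argument is also an algorithm. Start from $X_\lambda$, and take $d=1,2,\dots$ in turn. For each $\mu$, add the unique element of $v\ZZ[v]\,q^dX_\mu$ that makes the coefficient of $q^d$ at the initial word of $\mu$ symmetric in $v$. Since $L(\lambda)$ is a quotient of the baby Verma module, whose degrees are at most $\sum_{i=1}^n(ri-1)$, finitely many steps determine $C_\lambda$. The class of the baby Verma module is $\prod_{i=1}^n(1-q^{ri})[M(\lambda)]$, so inverting (b) gives its graded composition multiplicities.

\section{The coinvariant ring at arbitrary parameters.}

Let $W=G(r,p,n)$, and let $R$ be its coinvariant ring. Write $f_\mu$ for the non-symmetric Jack polynomials at $\kappa=0$, normalized as in \cite{Gri1}. Encode $\mu$ by the numbers $0<\xi_1<\dots<\xi_n$ given by $\xi_{w_\mu(i)}=\mu_i+1-i/(n+1)$. The Steinberg weights of \cite{Gri1} are exactly the $\mu$ that lie in the parallelepiped
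\begin{equation}\label{box}
0<\xi_1<r/p,\qquad0<\xi_{k+1}-\xi_k<r\quad(1\le k<n).
\end{equation}
Their colored descent classes correspond to the non-decreasing rearrangements $m=(\lfloor\xi_1\rfloor,\dots,\lfloor\xi_n\rfloor)$. Let $R_m$ be the span in $R$ of the $f_\mu$ in the class $m$. Define $N(m)\in\ZZ_{\geq0}^n$ by
\begin{equation*}
N_k(m)=\left|\{1\le P\le m_k\mid d_{-P}-d_0=r(k-1)c_0\}\right|.
\end{equation*}

\begin{theorem}\label{coinvariant theorem}
Suppose $\kappa=0$ and $c_0\ne0$. The $f_\mu$ for Steinberg weights $\mu$ are a basis of $R$, and $R=\bigoplus R_m$ is a decomposition into pairwise non-isomorphic irreducible $\mathcal H$-modules.

The $\HH$-submodules of $R$ are the sums $\bigoplus_{N(m)\in U}R_m$, where $U\subset\ZZ_{\ge0}^n$ is closed upward in the componentwise order. The composition factors are the non-zero sums $\bigoplus_{N(m)=N}R_m$, and each occurs once. In particular
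\begin{equation*}
L(\one)=\bigoplus_{N(m)=0}R_m,
\end{equation*}
and $R$ is irreducible exactly if $d_{-P}-d_0\neq r(k-1)c_0$ for all $1\le P<r/p$ and $1\le k\le n$.
\end{theorem}
\begin{proof}
We use Lemma 4.1 of \cite{Gri1}. At $\kappa=0$ the operator $\sigma_i$ acts on $f_\mu$ as $s_i$ or as $s_i+(w_\mu(i+1)-w_\mu(i))^{-1}$. So the polynomials $f_\mu$ do not depend on the parameters. By Theorem 5.2 of \cite{Gri1} and its proof, those outside \eqref{box} span the ideal generated by the invariants of positive degree, and the rest are a basis of $R$.

The $\ttt$-weight of $f_\mu$ determines the $\mu_i$ modulo $r$, up to a common shift by a multiple of $r/p$. The eigenvalues $d_{-\mu_i-1}-d_0-r(w_\mu(i)-1)c_0$ then determine $w_\mu$, and \eqref{box} determines $\mu$. So the weights on $R$ are distinct. A subspace is therefore an $\mathcal H$-submodule exactly if it is spanned by $f_\mu$'s and stable under the $\sigma_i$. It is an $\HH$-submodule exactly if it is also stable under $\Phi$ and $\Psi$.

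Each intertwiner crosses one hyperplane. The coefficient of $\sigma_i$ can vanish only on a hyperplane $\xi_{k+1}-\xi_k\in r\ZZ$, and none of these meets the interior of \eqref{box}. The coefficient of $\Phi$ is $1$. The coefficient of $\Psi$, crossing $\xi_k=P$ downward, is $d_{-P}-d_0-r(k-1)c_0$.

The part of \eqref{box} with given $m$ is convex, so $R_m$ is irreducible for $\mathcal H$. No intertwiner lowers a coordinate of $N$. Conversely, if $N(m)\le N(m')$, a minimal gallery from a Steinberg weight of class $m$ to one of class $m'$ stays in \eqref{box} and has only non-zero coefficients. This gives the submodules and the composition factors.

Finally, the largest value of $m_k$ is $r/p-1+(k-1)r$. Since $d_{-P}$ has period $r/p$ and $c_0\neq0$, the criterion for irreducibility follows.
\end{proof}

Thus the descent representations survive at all parameters with $c_0\ne0$. Only the way in which they assemble into $\HH$-modules changes. For other lowest weights the Jack polynomials may acquire poles at $\kappa=0$, and the recursion of Theorem \ref{main theorem} takes the place of the closed formula.

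\end{document}
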